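# Converses to the black hole topology theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Outermost apparent horizons admit metrics of positive scalar curvature. We prove the converse for time-symmetric initial data in spacetime dimension five: every closed orientable 3-manifold of positive scalar curvature is the outermost horizon of an asymptotically flat, scalar-flat 4-manifold. With nonnegative scalar curvature one can also prescribe the horizon metric and any mass above the Penrose bound. We classify the simply connected horizons of every dimension at least five. For initial data that are not time-symmetric we prove the converse in all dimensions.

## 1. Introduction

An *exterior region* is a complete connected Riemannian manifold $(M^{n+1},g)$ such that:

- $M$ has one end, which is asymptotically flat, and $R\ge0$;
- $\Sigma=\partial M$ is compact and minimal;
- every closed immersed minimal hypersurface of $M$ lies in $\Sigma$.

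For $n\ge7$ the last condition includes hypersurfaces with a singular set of codimension at least seven. We call $\Sigma$ the *horizon*, and we write PSC for positive scalar curvature.

The known necessary conditions are these.

- $\Sigma$ admits a PSC metric, and its induced metric $h$ satisfies $\lambda_1(-\Delta_h+\frac12R_h)\ge0$. This is due to Hawking for $n=2$, and to Cai, Galloway and Schoen in general [CG, GS, Ga].
- $\Sigma$ is an oriented boundary, because $M$ is orientable. Otherwise one could minimize area between the two ends of the orientation cover.
- For $n\le 6$ the mass is at least $m_P(h)=\frac12(|\Sigma|_h/|S^n|)^{(n-1)/n}$. This is the Penrose inequality of Huisken–Ilmanen, Bray and Bray–Lee [BL].

Dahl and Larsson [DL] asked whether every bounding PSC manifold is a horizon. Following Schwartz [Sch], they realized the unit normal bundles of submanifolds of $\mathbb R^{n+1}$ of codimension at least three. For $n=3$ the components of these are $S^3$ and $S^1\times S^2$. Other constructions give black rings [ER], supersymmetric lenses $L(p,1)$ [KL, TN], and all lens spaces under weaker asymptotic conditions [KR]. Kazaras [Ka] constructed PSC null-bordisms of PSC 3-manifolds, without excluding interior minimal hypersurfaces.

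Li and Zhang [LZ] proved that if $M^4$ embeds in $S^4$, then each component of $\Sigma$ is $S^3$ or $\#^l(S^1\times S^2)$. They asked whether $l>1$ occurs, and whether other space forms, such as the Poincaré sphere, can be horizons at all.

Extending [MS, CM], Li and Mantoulidis [LM] showed that for connected $\Sigma^3$ the infimum of the masses of exterior regions with horizon $(\Sigma,h)$, the Bartnik mass, is $c(\Sigma)|\Sigma|_h^{2/3}$ if such regions exist. They computed $c(S^3)$ and left the other cases open.

Call $h$ *admissible* if $\lambda_1(-\Delta_h+\frac12R_h)>0$. Say that $h$ is *sharply realized* if, for every $m>m_P(h)$:

**(a)** $(\Sigma,h)$ is the horizon of an exterior region that is isometric, outside a compact set, to the Schwarzschild end of mass $m$;

**(b)** the same manifold carries scalar-flat exterior metrics whose masses converge to $m$, and whose horizon metrics are conformal to $h$ and converge to $h$ in $C^1$.

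**Theorem A.** *A closed 3-manifold, connected or not, is a horizon if and only if it is orientable and admits a PSC metric. Every admissible metric on such a manifold is sharply realized.*

So all connected sums of spherical space forms and copies of $S^1\times S^2$ occur in vacuum, and the Penrose inequality is sharp for each topology. Together with [LM], this shows that a connected $(\Sigma^3,h)$ is a horizon exactly when it satisfies the necessary conditions above. Its Bartnik mass is then $m_P(h)$.

**Theorem B.** *A closed simply connected manifold of dimension $n\ge5$ is a horizon if and only if it admits a PSC metric and is an oriented boundary. It then carries a sharply realized metric. So does the boundary of any connected oriented $(n+1)$-dimensional handlebody, $n\geq 5$, with handles of index at most $n-2$, whatever its fundamental group.*

For example, all exotic 7-spheres are horizons in vacuum. The next result shows that the theorem of Li and Zhang is sharp.

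**Theorem C.** *If every component of $\Sigma^3$ is $S^3$ or some $\#^l(S^1\times S^2)$, the exterior regions in Theorem A can be chosen to embed smoothly in $\mathbb R^4$.*

Finally, consider one-ended asymptotically flat data $(M,g,K)$ satisfying the dominant energy condition. For a hypersurface $S$ put $\theta=H+\operatorname{tr}_SK$. A *trapped domain* is a compact domain whose frontier in $\operatorname{int}M$ is smooth and has $\theta\le0$ for the outward normal. We call $\partial M$ an *outermost marginally outer trapped surface* (MOTS) if $\theta=0$ on it and there is no trapped domain.

**Theorem D.** *A closed manifold $\Sigma$ of dimension $n\ge2$ is the outermost MOTS of such data if and only if it admits a PSC metric and bounds a compact manifold. One can take $M=W\setminus\{\mathrm{point}\}$ for any compact connected $W$ with $\partial W=\Sigma$.*

Theorem D is much softer than the others, since its data contain a rapidly expanding region. We do not settle the time-symmetric problem for all manifolds of dimension $n\ge4$, and we make no claim about stationary solutions.

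**Method.** We join $\Sigma$ to the round sphere by PSC cobordisms swept out by mean convex hypersurfaces. This combines the collars of Mantoulidis and Schoen [MS] with surgery. Mean convexity allows surgery in codimension two [LMi], whereas PSC in general requires codimension three [GL]. The main point is to carry out the necessary codimension-two surgeries while keeping both conditions (Propositions 4.2(ii) and 5.1).

## 2. Monotone cobordisms

Horizons have dimension $n\ge3$ until Section 7. A smooth function $f$ on a Riemannian manifold is *mean convex* if
$$\operatorname{tr}_P\nabla^2f\ge0\quad\text{for every tangent hyperplane }P\subset\ker df,$$
with strict inequality at critical points. It is *strictly mean convex* if the inequality is always strict. At a regular point this trace is $|\nabla f|H$, where $H$ is the mean curvature of the level set.

Under $g\mapsto e^{2w}g$ in dimension $n+1$, this trace and the scalar curvature become
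$$e^{-2w}\big(\operatorname{tr}_P\nabla^2f+n\langle\nabla w,\nabla f\rangle\big),\qquad e^{-2w}\big(R-2n\Delta w-n(n-1)|\nabla w|^2\big).\tag{1}$$
For $g=N^2dt^2+h_t$, with $A$ the second fundamental form of the slices,
$$R_g=R_{h_t}-2\frac{\Delta_{h_t}N}{N}-\frac2N\partial_tH-H^2-|A|^2.\tag{2}$$
In particular, $h$ is admissible exactly when $u^2dt^2+h$ has PSC for some positive function $u$ on $\Sigma$.

A *monotone cobordism* from $(\Sigma_0,h_0)$ to $(\Sigma_1,h_1)$ is a compact PSC manifold $X$ with boundary $\Sigma_0\sqcup\Sigma_1$, together with a mean convex function $f$. Near each boundary component we require that $g=u^2dt^2+h_i$ with $u$ independent of $t$, and that $f=f(t)$ with $f'>0$. Here $\partial_t$ points inward along $\Sigma_0$ and outward along $\Sigma_1$.

By changing $f$ in the collars and composing with an affine map, we may assume $f:X\to[0,1]$ and $f^{-1}(i)=\Sigma_i$. Monotone cobordisms can be composed. To match two functions $u$ for the same $h$, insert a cylinder $u_t^2dt^2+h$, where $u_t$ runs through their convex combinations. It has PSC by (2).

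Two admissible metrics are in the same *class* if, up to a diffeomorphism, they are joined by a path of admissible metrics.

**Lemma 2.1** (cf. [MS, LM]).

1. *Every class contains a PSC metric. A closed orientable 3-manifold carries at most one class.*
2. *If two metrics are in the same class and corresponding components have equal volumes, they are joined by a monotone cobordism diffeomorphic to a product.*

*Proof.* (1) Choose $u=e^w$ with $R_h-2\Delta w-2|\nabla w|^2>0$. For $s\in[0,1]$ put $a=s/(n-1)$, $b=1-s$, $h_s=e^{2aw}h$ and $u_s=e^{bw}$. Then
$$R_{h_s}-2\Delta_{h_s}u_s/u_s=e^{-2aw}\big(R_h-2\Delta w-c|\nabla w|^2\big),$$
where $c=(n-1)(n-2)a^2+2(n-2)ab+2b^2\le2$. This is positive, and $u_1=1$. The second statement now follows from Marques's theorem [Ma] that the moduli space of PSC metrics on a closed orientable 3-manifold is path connected.

(2) Take a smooth admissible path $h_t$, constant near its ends. After rescaling components and applying Moser's lemma, its volume form is independent of $t$. Choose $u_t>0$, constant in $t$ near the ends, with $R_{h_t}-2\Delta u_t/u_t>0$. The slices of $L^2u_t^2dt^2+h_t$ have $H=0$ and $|A|=O(1/L)$. By (2) this metric has PSC for large $L$. ∎

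For classes $\mathcal S_0,\mathcal S_1$, write $\mathcal S_0\rightsquigarrow\mathcal S_1$ if for every $(\Sigma_0,h_0)\in\mathcal S_0$ and every $\varepsilon>0$ there is a monotone cobordism to some $(\Sigma_1,h_1)\in\mathcal S_1$ with $|\Sigma_1|\le(1+\varepsilon)|\Sigma_0|$. This relation is transitive and compatible with disjoint unions. A class is *good* if it is related in this way to the class of the round $S^n$.

A *tube* in a cobordism is an isometrically embedded Riemannian product $V\times[0,L]$ on which $f$ depends only on the second variable, where $V\times\{0\}\subset\Sigma_0$ and $V\times\{L\}\subset\Sigma_1$ are open and nonempty. Tubes make the area condition automatic.

**Lemma 2.2.** *Suppose a monotone cobordism joins members of $\mathcal S_0$ and $\mathcal S_1$, and every incoming component meets a tube. Then $\mathcal S_0\rightsquigarrow\mathcal S_1$.*

*Proof.* The cross-section $(V,h)$ of a tube has PSC. Let $G\sim r^{2-n}$ be a positive harmonic function on a punctured ball in $V$. Let $\chi$ be a cutoff supported in that ball and equal to $1$ near its centre. Let $\Phi$ be smooth and concave, with $\Phi(s)=s$ for $s\le1$ and $\Phi$ constant for $s\ge2$. Put
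$$v=1+\delta\chi\,T\,\Phi(G/T).$$
Then $\Delta v\le0$ where $\chi=1$, and $\Delta v=O(\delta)$ elsewhere, uniformly for large $T$. Hence $v^{4/(n-2)}h$ has PSC for all $0\le\delta\le\delta_0$ and all large $T$. For $\delta=\delta_0$ its volume tends to infinity with $T$.

Making this change along the whole tube adds any prescribed volume to an incoming component, and the same volume to $\Sigma_1$. It preserves monotonicity and both classes.

Given $h_0\in\mathcal S_0$, inflate the incoming components until their volumes are one large multiple of those of $h_0$. The difference $|\Sigma_1|-|\Sigma_0|$ is unchanged, so the ratio is close to $1$. Rescale and apply Lemma 2.1(2). ∎

## 3. From cobordisms to exterior regions

**Proposition 3.1.** *Every metric in a good class is sharply realized.*

*Proof of (a).* Fix $m>m_P(h)$. Take a monotone cobordism from $(\Sigma,h)$ that ends in a round cylinder $ds^2+b_0^2g_{S^n}$ with $b_0^{n-1}<2m$. We may take $f=t$ near $\Sigma=\{t=0\}$. Continue the metric as $ds^2+b(s)^2g_{S^n}$, where $b=b_0+e^{-1/s}$ for $0<s\le s_1$, and continue $f$ with $\partial_sf>0$. For small $s_1$ the metric still has PSC.

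Multiply it by $e^{2\varepsilon\beta(f)}$. Here $\beta$ is nondecreasing, $\beta(f)=f^2$ near $\Sigma$, $\beta'(f)>0$ in the interior up to the level $s=s_1/2$, and $\beta(f)$ is constant near $s=s_1$. For small $\varepsilon$, (1) shows that $R>0$, that $\Sigma$ is minimal with metric $h$, and that $f$ is strictly mean convex off $\Sigma$.

Near the outer boundary, the new area radius $b$ is a coordinate, and
$$g=\frac{db^2}{1-2\mathfrak m(b)b^{1-n}}+b^2g_{S^n},\qquad R=2n\,b^{-n}\,\mathfrak m'(b).$$
If $s_1$ and $\varepsilon$ are small, then $\mathfrak m<m$ there. Extend $\mathfrak m$ to a nondecreasing function that satisfies $2\mathfrak m<b^{n-1}$ and is eventually equal to $m$. Extend $f$ with $\partial_bf>0$, and $f=b$ for large $b$. We obtain $(M,g)$ with $R\ge0$ and a proper function $f\ge0$ that is strictly mean convex off $\Sigma=f^{-1}(0)$.

Suppose a compactly supported stationary $n$-varifold has $t_1=\max f>0$ on its support. By compactness there is $\Lambda$ such that
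$$\operatorname{tr}_P\nabla^2f+\Lambda\big|df|_P\big|^2>0$$
for all hyperplanes $P$ over $\{t_1/2\le f\le t_1\}$. Take $t_0<t_1$ close to $t_1$, and let $F=\exp(-1/(f-t_0))$ on $\{f>t_0\}$, extended by zero. Then $\operatorname{tr}_P\nabla^2F>0$ on $\{t_0<f\le t_1\}$. So the first variation along $\nabla F$ is positive, a contradiction. Thus $M$ is an exterior region. ∎

There is no trapped domain either. The maximum of $f$ on such a domain would lie on its frontier $S$, where $0\ge\Delta_Sf=\operatorname{tr}_{TS}\nabla^2f-|\nabla f|H_S>0$.

*Proof of (b).* We absorb most of the scalar curvature by rapid oscillations that leave the mean curvature of the level sets unchanged. We remove the rest conformally. Compare [Lo] for the use of $C^0$-small deformations to lower scalar curvature. Put $a=4n/(n-1)$ and fix $p>n+1$.

*Step 1: the limiting conformal factor.* Let $\zeta:M\to[0,1]$ be smooth and compactly supported in $\{f>0,\ df\ne0,\ R>0\}$. On a fixed collar $\{t\le t_0\}$ of $\Sigma$, take $\zeta$ to be a nondecreasing function of $t$. The critical set of $f$ has measure zero, since $\nabla^2f\ne0$ there. So we can let $\zeta$ vary with $R_\zeta=(1-\zeta^2)R\to0$ in $L^p$. Solve
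$$-a\Delta v+R_\zeta v=0,\qquad\partial_tv|_\Sigma=0,\qquad v\to1\text{ at infinity}.$$
As $R_\zeta\to0$, we have $v\to1$ in $W^{2,p}$, hence in $C^1$, on compact sets. On the end, $v$ is harmonic and $|\nabla v|\le o(1)b^{-n}$.

On the collar, $y=\partial_tv$ vanishes at $t=0$. Since $\zeta'\ge0$, it satisfies
$$(-a\Delta+R_\zeta)y\ge a[\partial_t,\Delta]v-(1-\zeta^2)(\partial_tR)v.$$
The right side tends to zero in $L^p$. Compare $y$ with the solution of the corresponding equation that equals $0$ at $t=0$ and $-\sup|y|$ at $t=t_0$. That solution tends to zero in $C^1$, so $\partial_tv\ge-o(1)\,t$.

For $P\subset\ker df$, the trace $\operatorname{tr}_P\nabla^2f$ is at least $ct$ on the collar, at least $c/b$ on the end, and at least $c$ in between. By (1), we can fix $\zeta$ so that $f$ satisfies bounds of the same form for $v^{4/(n-1)}g$.

*Step 2: oscillations.* Write $\zeta^2=\sum_i\zeta_i^2$ as a finite sum, with each $\zeta_i$ smooth and compactly supported in a flow box of $\nabla f$ inside $\{f>0,\,R>0\}$. In that box write $g=N^2df^2+\sum_k(e^k)^2$. Choose smooth 1-periodic functions $\sigma_i$ with disjoint supports and $\int_0^1(\sigma_i')^2=\frac12$. Define $g_j$ by replacing $(e^1)^2+(e^2)^2$ in the $i$-th box with
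$$e^{2w_i}(e^1)^2+e^{-2w_i}(e^2)^2,\qquad w_i=j^{-1}N\zeta_i\sqrt R\,\sigma_i(jf).$$
These changes have disjoint supports. They preserve $N$ and the volume forms of the level sets, and therefore $H$. All derivatives of $w_i$ along the level sets are $O(1/j)$. So (2) gives
$$R_{g_j}=R-\sum_i\Big(2\zeta_i^2R\,\sigma_i'(jf)^2+2\zeta_i\sqrt R\,(A_{11}-A_{22})\,\sigma_i'(jf)\Big)+O(1/j).$$
Thus $R_{g_j}$ is bounded and converges weak-$*$ to $R_\zeta$. The metrics $g_j$ are uniformly Lipschitz and converge uniformly to $g$.

By the Sobolev and Rellich theorems, the forms $\int a|\nabla\phi|^2+R_{g_j}\phi^2$ are uniformly coercive in the Dirichlet norm for large $j$. Hence we can solve $-a\Delta_{g_j}v_j+R_{g_j}v_j=0$ with the boundary conditions of Step 1. The $v_j$ are bounded in $W^{2,p}$ on compact sets, and every limit solves the equation for $v$. So $v_j\to v$ in $C^1$ on compact sets. The convergence is smooth near $\Sigma$, where $g_j=g$, and $|\nabla(v_j-v)|\le o(1)b^{-n}$ on the end.

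For large $j$, therefore, $v_j>0$, the metric $v_j^{4/(n-1)}g_j$ is scalar flat, $\Sigma$ is minimal, and $f$ is strictly mean convex off $\Sigma$. This is an exterior region, as in (a). Its mass and horizon metric approach $m$ and $h$ when first $j\to\infty$ and then $R_\zeta\to0$. ∎

## 4. Surgery in both directions

Large scalar curvature can be traded for mean convexity.

**Lemma 4.1.** *Let $X$ be a compact cobordism, with $f:X\to[0,1]$ regular along $\partial X$ and $f^{-1}(i)=\Sigma_i$. Let $g_j$ be PSC metrics that are products on fixed collars, where $f$ depends only on the collar variable. Suppose they have a common tube, on which $df\neq0$. Let $\chi:X\to[0,1]$ be smooth, equal to $1$ outside a compact subset of the tube, and independent of the interval variable in the tube. Assume that:*

1. *$\nabla f,\nabla^2f,\nabla\chi,\nabla^2\chi$ are bounded on $\operatorname{supp}\chi$, uniformly in $j$;*
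2. *for some $c>0$ independent of $j$, $\operatorname{tr}_P\nabla^2f>0$ for all hyperplanes $P$ at points where $|\nabla f|\le c$;*
3. *$\min_{\operatorname{supp}\chi}R_{g_j}\to\infty$.*

*Then for large $j$ a conformal change of $g_j$ makes $X$ a monotone cobordism. It preserves the boundary classes and leaves the metric on $\{\chi=0\}$ unchanged.*

*Proof.* Let $\beta$ be nondecreasing and constant near $0$ and $1$, with $\beta'(f)=1$ outside the collars. Put $w=\Lambda\chi\beta(f)$. Since $\nabla\chi\perp\nabla f$,
$$\langle\nabla w,\nabla f\rangle=\Lambda\chi\beta'(f)|\nabla f|^2\ge0.$$
So $f$ stays mean convex for $e^{2w}g_j$ in the collars, in the tube, and where $|\nabla f|\le c$. Everywhere else $\langle\nabla w,\nabla f\rangle\ge\Lambda c^2$. By (1), a large $\Lambda$ independent of $j$ makes $f$ mean convex there too.

Now $\nabla w$ and $\nabla^2w$ are uniformly bounded and supported in $\operatorname{supp}\chi$. For large $j$ the metrics $e^{2sw}g_j$, $0\le s\le1$, therefore all have PSC. They all have the form $u^2dt^2+h$ near the boundary, so the classes are preserved. ∎

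We will check the second hypothesis with the following observation. It holds because every hyperplane meets every 2-plane in at least a line.

$(*)$ *If $\nabla^2f\ge-\frac1{2n}g$ at a point, and $\nabla^2f\ge\frac12g$ on some 2-plane there, then $\operatorname{tr}_P\nabla^2f>0$ for every hyperplane $P$.*

Next consider a smooth metric on a compact manifold with $O(q+1)$-symmetry, of the form $\bar g+\rho^2g_{S^q}$ away from the axis $\{\rho=0\}$. Put
$$g_\varphi=\bar g+\varphi(\rho)^2g_{S^q},\qquad\kappa=\rho\varphi'/\varphi.$$
The warped product formula reads
$$R_{g_\varphi}=R_{\bar g}+q(q-1)\Big(\frac{1-\varphi'^2}{\varphi^2}+\kappa^2\frac{1-|\nabla\rho|^2}{\rho^2}\Big)-2q\kappa\frac{\bar\Delta\rho}{\rho}-2q\frac{\varphi''}{\varphi}|\nabla\rho|^2.\tag{3}$$
The functions $R_{\bar g}$, $(1-|\nabla\rho|^2)/\rho^2$ (for $q\geq2$) and $\bar\Delta\rho/\rho$ are, up to sign, sums of sectional curvatures of the original metric. So they are bounded.

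For an invariant function $f$, the gradient does not depend on $\varphi$. In orthonormal frames,
$$\nabla^2_{g_\varphi}f=\bar\nabla^2f\ \oplus\ \kappa\,\frac{\langle\nabla f,\nabla\rho\rangle}{\rho}\,I_q.\tag{4}$$

**Proposition 4.2.** *Let $\Sigma'$ be obtained from $\Sigma^n$ by surgery on an embedded $S^{k-1}\times D^{q+1}$, where $k+q=n$, $k\ge1$ and $q\ge2$. Let $\mathcal S$ be a class on $\Sigma$.*

*(i) There is a class $\mathcal S'$ on $\Sigma'$ with $\mathcal S\rightsquigarrow\mathcal S'$.*

*(ii) If $k\ge2$, there is a class $\mathcal S'$ on $\Sigma'$ with $\mathcal S'\rightsquigarrow\mathcal S$.*

*Proof.* By Lemma 2.1 and the isotopy form of the Gromov–Lawson theorem [Gaj, EF], $\mathcal S$ contains a PSC metric $h$ that on $S^{k-1}\times D^{q+1}$ equals
$$g_{S^{k-1}}+dr^2+\rho(r)^2g_{S^q}.$$
Here the second factor is a torpedo: $\rho$ is concave, $\rho'''(0)<0$, and $\rho$ is a constant $\rho_0$ near the boundary.

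The trace $X$ of the surgery is the union of a product and
$$T=\{(x,y)\in\mathbb R^k\times\mathbb R^{q+1}:\ \big||y|^2-|x|^2\big|\le1,\ |x||y|\le1\}.$$
On $T$ let $f=\frac12(1+|y|^2-|x|^2)$, and extend it as the interval coordinate of the product. In case (ii) replace $f$ by $1-f$.

Choose an $O(q+1)$-invariant metric on $T$ with the following properties; no curvature condition is imposed.

- It is a product near the top and bottom, and it induces $h$ on $T\cap\Sigma$.
- Near the side $\{|x||y|=1\}$ it is the cylindrical part of $h$ plus $df^2$.
- Near the origin it is $2n|dx|^2+|dy|^2$ in case (i), and $|dx|^2+2n|dy|^2$ in case (ii).

Off the axis it has the form $\bar g+\rho^2g_{S^q}$. Replace it by $g_\varphi$, where
$$\varphi(\rho)=\rho\,(1+\rho^2/\delta^2)^{-1/4}.$$
This metric is smooth across the axis, because $\varphi$ is odd and $\varphi'(0)=1$. The function $\varphi$ is concave, $\frac12\le\kappa\le1$, and
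$$\frac{1-\varphi'^2}{\varphi^2}\ge\frac1{\varphi^2}-\frac1{\rho^2}=\frac1{\delta\big(\delta+\sqrt{\delta^2+\rho^2}\big)}.$$
By (3), $\min_TR_{g_\varphi}\to\infty$ as $\delta\to0$.

By (4), the Hessians of fixed invariant functions stay bounded, and $(*)$ holds on a fixed neighbourhood of the origin. The required 2-plane lies in the $y$-space in case (i) and in the $x$-space in case (ii). Outside that neighbourhood $|\nabla f|$ is bounded below independently of $\delta$.

It remains to extend the metric over the product part. Attach to $\Sigma\setminus(S^{k-1}\times D^{q+1})$ a neck $S^{k-1}\times S^q\times[0,L]$ along which the radius of $S^q$ changes slowly from $\rho_0$ to $\varphi(\rho_0)$. It has PSC for large $L$. Take the product with the interval and glue it to $T$.

The resulting metric on $\Sigma$ lies in $\mathcal S$. Indeed, the same construction with $(1-s)\rho+s\varphi(\rho)$, $0\le s\le1$, joins it through PSC metrics to $h$ with a lengthened neck.

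Apply Lemma 4.1 with $\delta\to0$ and a cutoff $\chi(|x||y|)$ that vanishes near the side of $T$ and on the product part. Then apply Lemma 2.2. ∎

## 5. Three-dimensional horizons

Let $Y$ be a closed oriented 3-manifold with an effective circle action without fixed points. Call $Y$ *positive* if the quotient orbifold $B$ is a 2-sphere with cone points and has positive orbifold Euler characteristic.

The manifold $S^1\times S^2$ is positive. So is every spherical space form, because its group is conjugate in $O(4)$ to a subgroup of $U(2)$ [Sc, §4], and so commutes with the Hopf action.

Let $x_0\in B$ be a cone point of order $p$. If there are no cone points, let $x_0$ be any point and put $p=1$. Over a disc $D$ about $x_0$ lies a solid torus, on which the action extends to the standard $T^2$-action. Let $\mu\in\mathbb Z^2=\pi_1(T^2)$ be its meridian. Let $\operatorname{pr}:\mathbb Z^2\to\mathbb Z$ be induced by $T^2\to T^2/S^1$, with the sign chosen so that $\operatorname{pr}(\mu)=p$. Choose $\mu'$ with
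$$\det(\mu,\mu')=\pm1,\qquad1\le p':=\operatorname{pr}(\mu')\le p.\tag{5}$$
Replace the solid torus by one with meridian $\mu'$. The result $Y'$ is again positive, with the order $p$ replaced by $p'$.

**Proposition 5.1.** *The trace of this surgery carries the structure of a monotone cobordism from $Y$ to $Y'$ with a tube.*

*Proof.* The orbifold $B$ has a metric $h$ of Gauss curvature $K>0$, with $K=1$ on a small disc $D$ about $x_0$. If $B$ is covered by $S^2$, take the round metric. Otherwise $B$ is a teardrop or a spindle, and we take a surface of revolution with strictly concave profile.

We first work on the 3-orbifold $B\times I$, where $I=[\frac\pi2-1,\frac\pi2+1]$. All changes take place inside $D\times I$ and are rotationally symmetric. We compute in the $p$-fold cover.

*Step 1: a round region.* Let $z_0=\frac\pi2-\tau$ with $\tau>0$ small. Choose a nondecreasing function $\omega$ on $I$, constant near the ends and equal to $\log\sin z$ near $z_0$, such that
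$$|\omega|+|\omega'|\le C\tau,\qquad\omega''\le C\tau.$$
To get it, let $\omega'$ rise slowly from $0$, follow $\cot z$ near $z_0$, and then decrease to $0$.

Let $w=\chi(x)\omega(z)$, where $\chi$ is a fixed radial cutoff supported in $D$ and equal to $1$ near $x_0$. The metric $dz^2+e^{2w}h$ has
$$R=2e^{-2w}(K-\Delta_hw)-4w_{zz}-6w_z^2\ge2K-C\tau>0.$$
The level sets of $f_1=-\cos z$ are umbilic, with principal curvatures $w_z\ge0$.

On a small closed ball of radius $r_0$ about $o=(x_0,z_0)$, the metric is round. It equals $dr^2+\sin^2r\,g_{S^2/\mathbb Z_p}$, where $r$ is the distance to $o$. There $\nabla^2f_1=(\cos z)\,g$ is positive definite.

*Step 2: a second incoming boundary.* The Hessian of $\log\tan(r/2)$ has eigenvalues $(-1,1,1)\cos r/\sin^2r$. So its trace on every 2-plane is nonnegative. Let $\chi_0(r)$ be a nonincreasing cutoff, equal to $1$ for $r\le r_0/2$ and to $0$ near $r_0$. For small $\varepsilon>0$, the Hessian of
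$$f_1+\varepsilon\chi_0(r)\log\tan(r/2)$$
has positive trace on every 2-plane in the punctured ball.

Fix $\varepsilon$. In this expression replace $f_1$ by $f_1(o)+\chi_1(r/\sigma)(f_1-f_1(o))$, where $\chi_1$ increases from $0$ to $1$ on $[1,2]$. Call the result $f$. As $\sigma\to0$, the function $f/\varepsilon$ on the rescaled annulus $\sigma\le r\le2\sigma$ converges in $C^2$, up to additive constants, to the Euclidean $\log r$. So for small $\sigma$ its level sets there are regular and have $H>0$. For $r\le\sigma$, $f$ depends only on $r$.

Replace the ball $\{r<\sigma\}$ by a Gromov–Lawson neck [GL]. This is a PSC metric $ds^2+b(s)^2g_{S^2/\mathbb Z_p}$ with $b'\ge0$ and $b$ constant near the inner end. Continue $f$ over it as a function of $s$ with positive derivative.

We now have a PSC orbifold with product collars and a mean convex function. Its incoming boundary is $B\sqcup S^2/\mathbb Z_p$ and its outgoing boundary is $B$. The rotation axis consists of two arcs: $e_-$, from the bottom to the inner end of the neck, and $e_+$, from there to the top. Along $e_+$ the derivative of $f$ is positive.

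*Step 3: opening the cone angle along $e_+$.* Near $e_+$ the metric is $\bar g+p^{-2}\rho^2d\vartheta^2$, with $\vartheta\in\mathbb R/2\pi\mathbb Z$. For any $\epsilon,\rho_1>0$ there is a smooth function $\varphi$ with
$$\varphi=\tfrac p{p'}\rho\ \text{ near }0,\qquad\varphi=\rho\ \text{ for }\rho\ge\rho_1,\qquad1-\epsilon\le\kappa\le1,\qquad\varphi''\le\epsilon\varphi.$$
To construct it, let $\varphi_1(0)=0$, and let $\varphi_1'$ decrease from $p/p'$ to $1$ with $|\rho\varphi_1''|\le\epsilon$. This is where $p'\le p$ is used. Then $\varphi_1'\le\varphi_1/\rho\le\varphi_1'+\epsilon$, and $\varphi_1=\rho+c$ for large $\rho$. Take $\delta\varphi_1(\rho/\delta)$ with $\delta$ small, and cut off the constant $c\delta$ on $[\rho_1/2,\rho_1]$.

Replace $\rho$ by $\varphi(\rho)$ in a thin neighbourhood of $e_+$. The result is a smooth orbifold $Q$ with cone angle $2\pi/p'$ along $e_+$, and the collars remain products. By (3) with $q=1$, the scalar curvature drops by at most $C\epsilon$. So it stays positive for small $\epsilon$.

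By (4), one principal curvature of each level set is multiplied by $\kappa$ and the other is unchanged. In the neck and outside the ball of radius $r_0$, both were nonnegative. In the compact part between, their sum was strictly positive. Hence $f$ is mean convex on $Q$ for small $\epsilon$.

*Step 4: the circle bundle.* Let $Z$ be the two-dimensional orbit space of the rotationally symmetric part of $Q$. In $Z\times T^2$, collapse the circle $\mu$ over $e_-$ and the circle $\mu'$ over $e_+$. Glue the result to the product of $I$ with the part of $Y$ over $B\setminus D$.

This gives a smooth 4-manifold $X$ with a locally free circle action. The isotropy groups over $e_-$ and $e_+$ have orders $p$ and $p'$, and the quotient orbifold is $Q$. The bottom boundary is $Y$ and the top boundary is $Y'$. The third boundary component is a union of solid tori with meridians $\mu$ and $\mu'$, so it is $S^3$ by (5).

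Choose a connection form $\alpha$ that is pulled back from the boundary on the collars, and from $Y$ over $(B\setminus D)\times I$. The metric $g_Q+\ell^2\alpha^2$ has scalar curvature $R_Q-O(\ell^2)$, which is positive for small $\ell$.

The fibres have constant length, so the level sets of the lifted function have the same mean curvature as in $Q$. At a critical point, the Hessian in $Q$ has eigenvalues $\lambda_1\le\lambda_2\le\lambda_3$ with $\lambda_1+\lambda_2>0$. The lifted Hessian has one more eigenvalue, equal to $0$, so its least trace on a hyperplane is still $\lambda_1+\lambda_2$. Thus $X$ is a monotone cobordism from $Y\sqcup S^3$ to $Y'$, with a tube over $B\setminus D$.

A torpedo metric on $D^4$, with $f$ the squared distance from the centre, is a monotone cobordism from the empty set to a round $S^3$. By Lemma 2.1 and rescaling, it can be used to cap the $S^3$ component. The cap is the cone on $S^3$, and it adds a corner to $Z$ at which $e_-$ and $e_+$ meet. The part over $Z$ then becomes the standard 2-handle
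$$\{(z_1,z_2)\in\mathbb C^2:\ \big||z_2|^2-|z_1|^2\big|\le1,\ |z_1z_2|\le1\}.$$
So the capped cobordism is the trace of the surgery. ∎

**Proof of Theorem A.** Necessity was recalled in the introduction. For sufficiency, recall that by Lemma 2.1 each orientable PSC 3-manifold has exactly one class.

If $p\ge2$, complete $\mu$ to a basis of $\mathbb Z^2$ and add a multiple of $\mu$ to the second vector. This gives $\mu'$ as in (5) with $p'<p$. Finitely many such surgeries turn any positive $Y$ into a circle bundle over $S^2$. For $p=1$, take $\mu'$ to be $\mu$ plus or minus the fibre class. This changes the Euler number by one in either direction, so finitely many further surgeries reach the Hopf bundle $S^3$.

Let $N$ be any closed connected oriented PSC 3-manifold. Form the Gromov–Lawson connected sum of $N$ with the cross-section of the tube in Proposition 5.1, and take the product with the interval. Lemma 2.2 gives $Y\#N\rightsquigarrow Y'\#N$. Hence $Y\#N\rightsquigarrow N$ for every positive $Y$.

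By the work of Schoen–Yau, Gromov–Lawson and Perelman, each component of $\Sigma$ is a connected sum of spherical space forms and copies of $S^1\times S^2$. Removing the summands one at a time gives $\Sigma\rightsquigarrow S^3\sqcup\dots\sqcup S^3$. Proposition 4.2(i) with $k=1$ merges these spheres. So the class of $\Sigma$ is good, and Proposition 3.1 applies. ∎

**Proof of Theorem C.** Read the preceding construction from infinity inward. The end, together with the cobordisms that merge spheres, is $\mathbb R^4$ minus finitely many balls.

Each remaining cobordism is either a product or the trace of a surgery on $S^1\times\{\mathrm{pt}\}$ in some $(S^1\times S^2)\#N$. Upside down, the latter is a 2-handle attached along a 0-framed unknot in a ball of $N$. If the region constructed so far lies in $\mathbb R^4$, this handle can be attached inside $\mathbb R^4$: push a spanning disc into an outer collar and thicken it. The theorem follows by induction. ∎

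## 6. Higher dimensions

Call a manifold *good* if it carries a good class. Proposition 4.2(ii) gives:

$(**)$ *If $\Sigma$ is obtained from a good $n$-manifold by surgeries on spheres $S^{k-1}$ with $2\le k\le n-2$, then $\Sigma$ is good.*

For $n=4$ this shows that $\#^l(S^2\times S^2)$ and $\#^l(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$ are good. By Freedman's classification, every closed simply connected smooth 4-manifold of signature zero is therefore homeomorphic to a horizon.

To treat spin manifolds that bound, but not as spin manifolds, we need some further good examples.

### 6.1 Actions of $SO(3)$

Let $G=SO(3)$, with bi-invariant metric $g_G$, act nontrivially and isometrically on a compact connected $(X,g)$. Any boundary is assumed to have a product collar. The *Cheeger deformation* $g_t$ is the metric for which
$$(X\times G,\ g+t^{-1}g_G)\to X,\qquad(x,\gamma)\mapsto\gamma^{-1}x,$$
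is a Riemannian submersion. It tends to $g$ as $t\to0$.

The vertical vectors at $(x,1)$ are $(U^*,U)$, where $U^*$ is the action field of $U$. Write $(v',v'')$ for the horizontal lift of $v$. The map $v\mapsto v'$ is injective, and the lift is $(v,0)$ if $v$ is orthogonal to the orbit. By O'Neill's formula, positive sectional curvature is preserved. For invariant $f$, the gradient is unchanged and
$$\nabla^2_{g_t}f(v,v)=\nabla^2_gf(v',v'),\qquad|v'|_g\le|v|_{g_t}.\tag{6}$$

We use the following form of the theorem of Lawson and Yau [LY]. A proof of their theorem by Cheeger deformation is due to Cavenaghi, e Silva and Sperança.

**Lemma 6.1.** *$\min R_{g_t}\to\infty$ as $t\to\infty$, uniformly for $g$ in a compact family of invariant metrics.*

*Proof.* By doubling we may assume $X$ is closed. Let $r$ be the distance to the fixed set, or $r=1$ if that set is empty. The group $G$ has no two-dimensional subgroup. Compactness and linearization along the fixed set therefore show that the form $U\mapsto|U^*|^2$ has two eigenvalues $\lambda_1,\lambda_2\ge cr^2$. Consider a sequence of metrics and points with $t\to\infty$. After passing to a subsequence there are two cases.

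Suppose $tr^2$ is bounded below. For orthonormal eigenvectors $U_i$, the vectors $(U_i^*,-t\lambda_iU_i)$ are horizontal and orthogonal. Their $G$-components are orthogonal and carry the fractions $t\lambda_i/(1+t\lambda_i)$ of their squared lengths. The $G$-factor has constant curvature proportional to $t$. All other terms in O'Neill's formula are bounded below, so $R_{g_t}\ge c't-C$.

Suppose instead that $tr^2\to0$. Centred at the nearest fixed point, $tg_t$ subconverges smoothly to the Cheeger deformation, with parameter $1$, of a nontrivial orthogonal representation. Our points converge to its origin. There O'Neill's tensor is nonzero, being given by the forms $(v,w)\mapsto\langle Uv,w\rangle$. So the limit has positive scalar curvature at the origin, and $R_{g_t}\ge c't$. ∎

Invariant metrics form a convex set. So on a closed connected manifold with a nontrivial $G$-action, the metrics $g_t$ for large $t$ define a *canonical class*, independent of $g$. For a linear action on a sphere this is the round class.

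**Lemma 6.2.** *Let $X$ be a connected cobordism between connected manifolds, with a nontrivial $G$-action. Let $f:X\to[0,1]$ be invariant and regular along the boundary, with $f^{-1}(i)=\Sigma_i$. Suppose each component $C$ of the critical set is a point or a circle, fixed pointwise. Suppose that near $C$ the function is equivariantly*
$$f=\mathrm{const}+\tfrac12(|y|^2-|x|^2)\quad\text{on }C\times E_-\times E_+,$$
*where $E_\pm$ are orthogonal representations and $\dim E_+\ge4$. Then $\Sigma_0\rightsquigarrow\Sigma_1$ for the canonical classes.*

*Proof.* The gradient lines of an invariant metric that run from $\Sigma_0$ to $\Sigma_1$ form a nonempty invariant open set. Using them, choose an invariant metric $g$ with product collars and an invariant tube, such that $g=g_C+2n|dx|^2+|dy|^2$ near each $C$. Choose an invariant $\chi$ as in Lemma 4.1 that vanishes on a smaller tube. The Cheeger deformation preserves these product structures.

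The orbits in any representation of $SO(3)$ of dimension at least four have codimension at least two. So at each point near $C$, some 2-plane in $E_+$ is orthogonal to the orbit. By (6), $(*)$ holds there for all $g_t$, and the required derivative bounds hold everywhere. Apply Lemmas 6.1, 4.1 and 2.2. ∎

**Lemma 6.3.** *The product class on $S^{m-1}\times\mathbb{HP}^2$ is good for $m\ge2$. The manifolds $T^2\times\mathbb{HP}^2$ and $\#^l(S^1\times S^{n-1})$, $n\ge5$, are good.*

*Proof.* Let $G$ act on $\mathbb{HP}^2$ by conjugating homogeneous coordinates. The canonical class of $S^{m-1}\times\mathbb{HP}^2$ is then the product class, since $\mathbb{HP}^2$ has positive sectional curvature. On $D^m\times\mathbb{HP}^2$ consider
$$-|x|^2+\chi(|x|)\,\frac{|q_1|^2+2|q_2|^2}{|q_0|^2+|q_1|^2+|q_2|^2},$$
where $\chi$ is nonincreasing, equal to $1$ near $0$ and to $0$ near $1$. This invariant Morse function has a maximum and two other critical points, with $E_+=\mathbb H^2$ and $E_+=\mathbb H$. Remove a small Morse ball about the maximum. This gives a cobordism $X_m$ from $S^{m-1}\times\mathbb{HP}^2$ to the linear sphere $S(\mathbb R^m\oplus\mathbb H^2)$. Lemma 6.2 applies, by the equivariant Morse lemma.

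It also applies to $S^1\times X_2$, which gives $T^2\times\mathbb{HP}^2\rightsquigarrow S^1\times S^9$. Equivariant surgery on $S^1\times\{\text{fixed point}\}$ has $E_+=\mathbb R\oplus\mathbb H^2$ and produces a linear $S^{10}$.

Finally, write $\#^l(S^1\times S^{n-1})=\partial(F\times D^{n-1})$, where $F$ is a disc with $l$ holes and $D^{n-1}\subset E_+=\mathbb R^3\oplus\mathbb R^{n-4}$. Filling the holes is a sequence of equivariant surgeries that ends at a linear sphere. Lemma 6.2 applies to their traces. ∎

**Lemma 6.4.** *Let $E\to N$ be an $\mathbb{HP}^2$-bundle with structure group $PSp(3)$, where $N$ is closed, simply connected and of dimension at least six. Then $E\times S^1$ is good.*

*Proof.* By [Sm], $N$ has a Morse function with one local maximum and no critical points of coindex one. So $N\times D^2$ minus a ball is a cobordism from $N\times S^1$ to a sphere $S^{m-1}$, with a Morse function $f$ whose critical points all have coindex at least two.

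Give this cobordism a metric with product collars and a tube, for which the inequalities in $(*)$ hold strictly near the critical points. Here $n=\dim E+1$. Choose a connection on the pulled-back bundle that is a product over the collars and the tube. Let $g_j$ be the submersion metric with totally geodesic fibres scaled by $1/j$.

Then $R_{g_j}=j^2R_{\mathbb{HP}^2}+O(1)$. The Hessian of a function pulled back from the base is its base Hessian, extended by zero, plus $O(1/j)$. So Lemmas 4.1 and 2.2 apply.

Over $S^{m-1}$ the bundle is trivial. For large $j$, linear interpolation of the base metric and of the connection shows that the outgoing class is the product class. That class is good by Lemma 6.3. ∎

### 6.2 Proof of Theorem B

Necessity was recalled in the introduction. By Proposition 3.1 it suffices to show that the manifolds in the theorem are good. For a handlebody, the 0- and 1-handles have boundary $\#^l(S^1\times S^{n-1})$. Lemma 6.3 and $(**)$ settle this case.

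Now let $\Sigma^n$, $n\ge5$, be a simply connected PSC manifold that is an oriented boundary. We claim that it is bordant to a good connected manifold $\Sigma_0$, by a spin bordism if $\Sigma$ is spin and by an oriented one otherwise. If $\Sigma$ is not spin, or is a spin boundary, take $\Sigma_0=S^n$.

In the remaining case we use three results. Here $\eta$ is the class of the nonbounding spin circle, and $\alpha:\Omega_*^{\rm Spin}\to KO_*$ is the index homomorphism.

- The kernel of $\Omega^{\rm Spin}_*\to\Omega^{SO}_*$ is the ideal generated by $\eta$. It lies in dimensions $8k+1$ and $8k+2$ ([ABP]; see [Sto, Ch. XI]).
- $\alpha$ vanishes on PSC manifolds [Hi].
- Every class in $\ker\alpha$ has an odd multiple represented by an $\mathbb{HP}^2$-bundle, with structure group $PSp(3)$, over a spin manifold [St].

Thus $[\Sigma]=\eta x$ with $\eta\,\alpha(x)=0$, and $n=8k+1$ or $8k+2$ with $k\ge1$. If $n=8k+2$, then $\alpha(x)=0$, because multiplication by $\eta$ is injective on $KO_{8k+1}$. If $n=8k+1$, then $\alpha(x)$ is even. Since $2\eta=0$, we may subtract from $x$ an even multiple of the $k$-th power of a spin 8-manifold with $\hat A=1$, and again $\alpha(x)=0$.

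Hence $[\Sigma]=[E\times S^1]$ for an $\mathbb{HP}^2$-bundle $E\to N$ with $\dim N=n-9$. If $\dim N\le1$, the bundle is trivial, and $[\Sigma]$ is represented by $S^1\times\mathbb{HP}^2$ or $T^2\times\mathbb{HP}^2$. These are good by Lemma 6.3. Otherwise $\dim N\ge8$. Since $BPSp(3)$ is simply connected, spin surgeries over it make $N$ connected and simply connected, and Lemma 6.4 applies. This proves the claim.

By $(**)$, surgeries on circles make $\Sigma_0$ simply connected while preserving goodness and its bordism class. As in [GL], interior surgeries make the bordism $W$ from $\Sigma_0$ to $\Sigma$ simply connected and make $(W,\Sigma)$ 2-connected. In the spin case one kills $\pi_2(W)$. In the nonspin case one kills the kernel of $w_2$ on $\pi_2(W)$.

Since $\dim W\ge6$, handle cancellation [Sm] builds $W$ on $\Sigma_0$ with handles of indices $2,\dots,n-2$ only. By $(**)$, $\Sigma$ is good. ∎

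## 7. Proof of Theorem D

An outermost MOTS admits a PSC metric by [GS, Ga], and capping the end shows that it bounds.

Conversely, remove a ball from $W$ to obtain $X$, with $\partial X=\Sigma\sqcup S$ and $S$ a sphere. Give $X$ any metric that is a product near the boundary, has PSC on $\Sigma$, and is round on $S$. Attach product cylinders of length $L$ along $\Sigma$ and $S$. Continue the outer cylinder by the rotationally symmetric end of Section 3. Call the result $(M,g)$.

Choose $k_0>0$ with $\operatorname{Ric}\ge-nk_0^2$ on $X$ and the cylinders. Let $d_0=\max_X\operatorname{dist}(\cdot,S)$. Neither constant depends on $L$.

Put $K=\lambda g$ for a function $\lambda\ge0$. Then $\theta=H+n\lambda$, and the dominant energy condition reads
$$R+n(n+1)\lambda^2\ge2n|\nabla\lambda|.$$
On the $(d_0+1)$-neighbourhood of $X$, let $\lambda$ be a constant $\lambda_0>k_0$ large enough for this inequality. Since $R>0$ on the cylinders, for large $L$ we can let $\lambda$ decrease slowly along them. On the inner cylinder, let it vanish exactly at $\partial M$. On the outer side, keep it positive until the coordinate spheres have $H>0$, and then bring it to zero within the region where $R>0$.

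Now $\theta=0$ on $\partial M$. All other slices of the inner cylinder, and all coordinate spheres from $S$ outward, have $\theta>0$.

Suppose $\Omega$ is a trapped domain. Comparison with the outermost coordinate sphere that meets it shows that $\Omega$ is disjoint from $S$ and from everything outside $S$.

If $\Omega$ meets $X$, take a shortest geodesic from $S$ to $\Omega$. Its length is at most $d_0$. Use the second variation of length with the fields $\cosh(k_0s)E_i$, where the $E_i$ are parallel orthonormal normal fields. Since $S$ is totally geodesic, this gives $H_{\partial\Omega}\ge-nk_0$ at the endpoint. There $\theta\ge n(\lambda_0-k_0)>0$, a contradiction.

So $\Omega$ lies in the inner cylinder. Comparison with the outermost slice that meets it again gives a point with $\theta>0$. Hence there is no trapped domain. ∎

## References

[ABP] D. Anderson, E. Brown, F. Peterson, *The structure of the spin cobordism ring*, Ann. of Math. 86 (1967).

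[BL] H. Bray, D. Lee, *On the Riemannian Penrose inequality in dimensions less than eight*, Duke Math. J. 148 (2009).

[CG] M. Cai, G. Galloway, *On the topology and area of higher-dimensional black holes*, Class. Quantum Grav. 18 (2001).

[CM] A. Cabrera Pacheco, P. Miao, *Higher dimensional black hole initial data with prescribed boundary metric*, arXiv:1505.01800.

[DL] M. Dahl, E. Larsson, *Outermost apparent horizons diffeomorphic to unit normal bundles*, arXiv:1606.08418.

[EF] J. Ebert, G. Frenck, *The Gromov–Lawson–Chernysh surgery theorem*, Bol. Soc. Mat. Mex. 27 (2021).

[ER] R. Emparan, H. Reall, *A rotating black ring solution in five dimensions*, Phys. Rev. Lett. 88 (2002).

[Ga] G. Galloway, *Rigidity of outermost MOTS: the initial data version*, arXiv:1712.02247.

[Gaj] P. Gajer, *Riemannian metrics of positive scalar curvature on compact manifolds with boundary*, Ann. Global Anal. Geom. 5 (1987).

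[GL] M. Gromov, H. B. Lawson, *The classification of simply connected manifolds of positive scalar curvature*, Ann. of Math. 111 (1980).

[GS] G. Galloway, R. Schoen, *A generalization of Hawking's black hole topology theorem to higher dimensions*, Comm. Math. Phys. 266 (2006).

[Hi] N. Hitchin, *Harmonic spinors*, Adv. Math. 14 (1974).

[Ka] D. Kazaras, *Desingularizing positive scalar curvature 4-manifolds*, arXiv:1905.05306.

[KL] H. Kunduri, J. Lucietti, *A supersymmetric black lens*, arXiv:1408.6083.

[KR] M. Khuri, J. Rainone, *Black lenses in Kaluza–Klein matter*, arXiv:2212.06762.

[LM] C. Li, C. Mantoulidis, *Metrics with $\lambda_1(-\Delta+kR)\ge0$ and flexibility in the Riemannian Penrose inequality*, arXiv:2106.15709.

[LMi] H. B. Lawson, M.-L. Michelsohn, *Embedding and surrounding with positive mean curvature*, Invent. Math. 77 (1984).

[Lo] J. Lohkamp, *Scalar curvature and hammocks*, Math. Ann. 313 (1999).

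[LY] H. B. Lawson, S.-T. Yau, *Scalar curvature, non-abelian group actions, and the degree of symmetry of exotic spheres*, Comment. Math. Helv. 49 (1974).

[LZ] C. Li, B. Zhang, *On the topology of stable minimal hypersurfaces in a homeomorphic $S^4$*, arXiv:2503.19313.

[Ma] F. C. Marques, *Deforming three-manifolds with positive scalar curvature*, Ann. of Math. 176 (2012).

[MS] C. Mantoulidis, R. Schoen, *On the Bartnik mass of apparent horizons*, arXiv:1412.0382.

[Sc] P. Scott, *The geometries of 3-manifolds*, Bull. London Math. Soc. 15 (1983).

[Sch] F. Schwartz, *Existence of outermost apparent horizons with product of spheres topology*, arXiv:0704.2403.

[Sm] S. Smale, *On the structure of manifolds*, Amer. J. Math. 84 (1962).

[St] S. Stolz, *Simply connected manifolds of positive scalar curvature*, Ann. of Math. 136 (1992).

[Sto] R. Stong, *Notes on Cobordism Theory*, Princeton, 1968.

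[TN] S. Tomizawa, M. Nozawa, *Supersymmetric black lenses in five dimensions*, Phys. Rev. D 94 (2016).
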